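# Uniform gluing of associatives, and a compact $G_2$-manifold with infinitely many rigid associative spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Bera's gluing theorem for asymptotically cylindrical associative submanifolds to configurations with arbitrarily many pieces, with a neck length that does not depend on the number of pieces. As an application we construct a compact manifold with holonomy $G_2$ that contains infinitely many disjoint, embedded, rigid associative 3-spheres. Their number grows at least exponentially with the volume.

## 1. Introduction

A 3-dimensional submanifold of a 7-manifold with a $G_2$-structure $\phi$ is *associative* if $\phi$ restricts to its volume form. A closed associative is *rigid* if its linearised deformation operator has trivial kernel.

### Previous results

Joyce [J, §12.6] obtained associatives in compact $G_2$-manifolds as fixed loci of involutions. Corti, Haskins, Nordström and Pacini [CHNP] found the first rigid ones, diffeomorphic to $S^1\times S^2$, in Kovalev's twisted connected sums [K]. Dwivedi, Platt and Walpuski [DPW] constructed associatives in generalised Kummer constructions.

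Bera [B, Theorem 5.3] proved that a transverse matching pair of asymptotically cylindrical (ACyl) associatives glues to a rigid associative once the neck is long enough. He obtained rigid copies of $S^3$, $\mathbb{RP}^3$ and $\mathbb{RP}^3\#\mathbb{RP}^3$. The required neck length depends on the pair, so for any one metric his theorem guarantees only finitely many associatives.

Braun, Del Zotto, Halverson, Larfors, Morrison and Schäfer-Nameki [BD+] conjectured that certain twisted connected sums contain infinitely many associative 3-spheres. Acharya, Braun, Svanes and Valandro [ABSV] found infinitely many associatives in certain $G_2$-*orbifolds*. To my knowledge, no smooth compact manifold with a metric of holonomy $G_2$ was known to contain infinitely many rigid associatives.

### New results

**Theorem A**, stated precisely in §2, glues any finite configuration $G$ of ACyl associatives taken from a compact family. It applies as soon as the neck parameter satisfies
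$$T\ge \max\{T_0,\ C\log\kappa(G)\},$$
where $\kappa(G)$ measures transversality and $T_0,C$ do not depend on $G$. Bera's theorem is the case of one configuration with two pieces. The uniformity leads to the following result.

**Theorem B.** *There is a closed simply connected 7-manifold $Y$ with a torsion-free $G_2$-structure $\phi_0$ of holonomy $G_2$ such that the following hold for every torsion-free $\phi$ in a $C^4$-neighbourhood of $\phi_0$.*

1. *$(Y,\phi)$ contains infinitely many pairwise disjoint, embedded, rigid associative 3-spheres. They represent infinitely many homology classes.*
2. *For some $c>0$ and all large $V$, at least $e^{cV}$ of them have volume at most $V$. The number of them in a single homology class is unbounded as the class varies.*
3. *The same statements hold with $S^3$ replaced by $\mathbb T^3$, or by the mapping torus of $-1:\mathbb T^2\to\mathbb T^2$.*

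The manifold $Y$ is a twisted connected sum of two blow-ups of $\mathbb P^3$. Theorem B shows that the phenomenon predicted in [BD+] occurs. It does not treat the particular manifolds and homology classes proposed there.

### Method

The cut-off argument in Lemma 2 comes from [SW] and [B]. We use it in supremum norms, as in the shadowing lemma of hyperbolic dynamics, so that the number of pieces never enters.

The pieces for Theorem B come from secant lines of space curves, arranged in a Smale horseshoe [S]. We build the horseshoe by perturbing a decoupled system, in the spirit of the anti-integrable limit [AA]. The idea of prescribing points and tangents of the base curve of a pencil appears in [MNS] and [B].

Different sheets of our associatives come arbitrarily close together, much closer than the gluing error. Embeddedness therefore needs a separate argument, which is given in §4.

## 2. The uniform gluing theorem

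Let $(Y_\pm,\phi_\pm)$ be a matching pair of ACyl $G_2$-manifolds [B, §2]. Use the matching map to write both ends as $(0,\infty)\times M$. Extend the cylindrical coordinates $t_\pm$ to smooth functions that are nonpositive on the compact parts.

The twisted connected sum $Y_T$ is formed by setting $t_++t_-=2T$. By Kovalev's theorem ([K, Theorem 5.34], in the form [B, Theorem 2.13]), for large $T$ it has a torsion-free $G_2$-structure $\phi_T$ such that, for some $\delta>0$ and all $r$,
$$\|\phi_T-\phi_\pm\|_{C^r(\{t_\pm\le 7T/4+1\})}\le C_re^{-\delta T}.\tag{1}$$

Let $P\subset Y_\pm$ be an embedded ACyl associative with cross-section $\Sigma\subset M$. Its deformation operator $D_P$ acts on normal fields and is asymptotic to $J\partial_t+D_\Sigma$. Let $K_P$ be its bounded kernel and $\iota:K_P\to\ker D_\Sigma$ the asymptotic limit map.

Fix $\alpha\in(0,1)$. The norm of weight $s$ is $\|u\|_{r,s}=\|e^{-st}u\|_{C^{r,\alpha}}$. Suppose $s>0$ is small compared with the decay rates and with the nonzero eigenvalues of $JD_\Sigma$. We use two standard facts [B, Lemma 4.4 and Proposition 4.5]:

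- In weight $s$, the operator $D_P$ is Fredholm, with kernel $K_P$ and cokernel isomorphic to $\ker\iota$.
- In weight $-s$, the operator $J\partial_t+D_\Sigma$ on $\mathbb R\times\Sigma$ is invertible.

Call $P$ a **tile** if $\iota$ is injective. A **compact family of tiles** is a set $\mathcal T$ of tiles with a compact metrisable topology such that the following hold locally on $\mathcal T$.

- The tiles are images of a fixed manifold under embeddings that vary continuously in $C^\infty_{\rm loc}$.
- On the ends these embeddings have the form $(t,z)\mapsto(t,\exp_{j(z)}\beta(t,z))$. The embeddings $j$ of the cross-section vary continuously in $C^\infty$, and $|\nabla^r\beta|\le C_re^{-\mu t}$ with uniform $C_r$ and $\mu>0$.
- The dimension of $\ker D_\Sigma$ is constant.

Every finite set of tiles is a compact family.

A **configuration** is a finite graph $G$ with a tile $P_v\in\mathcal T$ at each vertex $v$. Tiles may repeat. The sign of $v$ is that of the manifold $Y_\pm$ containing $P_v$. The edges at $v$ correspond bijectively to the ends of $P_v$. Each edge $e$ joins a positive vertex $e_+$ to a negative vertex $e_-$, and the two corresponding ends have the same cross-section $\Sigma_e$.

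For $k=(k_v)\in\bigoplus_vK_{P_v}$ put $(\partial k)_e=(\iota k_{e_+}-\iota k_{e_-})|_{\Sigma_e}$. Let $\kappa(G)\in[1,\infty]$ be the least constant such that
$$\max_v\|k_v\|_\infty\le\kappa(G)\max_e\|(\partial k)_e\|_\infty\quad\text{for all }k.$$

Write $P^R=P\cap\{t\le R\}$. Gluing the $P_v^T$ along their boundaries gives a closed 3-manifold $P_G$. On the neck belonging to $e$, both tiles are normal graphs over $\mathbb R\times\Sigma_e$. Interpolating between these graphs on $|t-T|\le1$ gives an immersion $F_G:P_G\to Y_T$.

**Theorem A.** *For every compact family of tiles $\mathcal T$ there are $T_0,\delta>0$ with the following property. Let $T\ge T_0$, and let $\phi$ be a $G_2$-structure on $Y_T$ with $\|\phi-\phi_T\|_{C^4}\le e^{-\delta T}$. Then for **every** configuration $G$ with*
$$\kappa(G)\le e^{\delta T/40}$$
*there is a normal field $u$ along $F_G$, with $\|u\|_{C^{1,\alpha}}\le e^{-\delta T/2}$, such that $\widetilde F_G=\exp u$ is a smooth rigid $\phi$-associative immersion.*

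To recover Bera's theorem, take $\mathcal T=\{P_+,P_-\}$ and $\phi=\phi_T$. His Hypothesis 5.1 says exactly that $P_\pm$ are tiles forming a two-vertex configuration with $\kappa<\infty$. In that case $F_G$ is an embedding with a tubular neighbourhood of uniform size, so $\widetilde F_G$ is an embedding.

## 3. Proof of Theorem A

In §§3–4, the constants $c,C>0$ and the meaning of "$T$ large" are independent of $T$, $\phi$, $G$ and the individual tile. Hölder norms are suprema of local norms. By compactness, the tiles have uniformly bounded geometry and tubular neighbourhoods of uniform size.

Regard $U_v=P_v^{7T/4}$ as a subset of $P_G$. After decreasing $\delta$, the map $F_G|_{U_v}$ is $O(e^{-\delta T})$-close in each $C^r$ to the inclusion of $U_v$. We identify nearby normal bundles by parallel transport and projection.

Since $\dim\ker D_\Sigma$ is locally constant, the nonzero eigenvalues of $JD_\Sigma$ stay away from zero on $\mathcal T$. Decrease $\delta$ again so that the two facts in §2 hold for all tiles with
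$$s=\delta/10.$$

**Lemma 1.** *Let $P\in\mathcal T$.*

*(a) If $\|u\|_{1,s}<\infty$, there is $k\in K_P$ with $\|u-k\|_{1,s}\le C\|D_Pu\|_{0,s}$.*

*(b) Every $k\in K_P$ satisfies $\|k\|_{C^{1,\alpha}}\le C\|k\|_\infty$, and $|k-\iota k|\le Ce^{-st}\|k\|_\infty$ on the ends.*

*Proof.* The operators $D_P$ and $J\partial_t+D_\Sigma$ depend continuously on $P$ in operator norm. The former are surjective in weight $s$, so by compactness they have uniformly bounded right inverses. This proves (a). Likewise, the latter have uniformly bounded inverses in weight $-s$.

The first bound in (b) is the Schauder estimate. For the second, let $\chi$ be a cut-off function supported on the ends and equal to 1 near infinity. Then $\|(J\partial_t+D_\Sigma)(\chi k)\|_{0,-s}\le C\|k\|_\infty$. Hence there is $u$ on the cylinder with $\|u\|_{1,-s}\le C\|k\|_\infty$ and $(J\partial_t+D_\Sigma)(\chi k-u)=0$.

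The solution $\chi k-u$ is $O(e^{s|t|})$, so its eigenfunction expansion shows that it is independent of $t$. It therefore equals $\iota k$. ∎

**Lemma 2.** *For $P\in\mathcal T$ and a normal field $w$ on $P^{3T/2}$, there is $k\in K_P$ with*
$$\|w-k\|_{C^{1,\alpha}(P^{T+2})}\le C\big(e^{sT}\|D_Pw\|_{C^{0,\alpha}}+e^{-sT/2}\|w\|_{C^{1,\alpha}}\big).$$

*Proof.* Let $\chi$ decrease from 1 to 0 on $3T/2-1\le t\le 3T/2$. Then
$$\|D_P(\chi w)\|_{0,s}\le C\|D_Pw\|_{C^{0,\alpha}}+Ce^{-3sT/2}\|w\|_{C^{1,\alpha}}.$$
Apply Lemma 1(a). Removing the weight on $P^{T+2}$ costs a factor $Ce^{sT}$. ∎

**The equation.** Let $\psi=*_\phi\phi$. For a $C^1$-small normal field $u$ along $F_G$ put $F_u=\exp u$, using the metric of $\phi_T$. Define a normal field $\mathfrak F(u)$ by
$$\langle\mathfrak F(u),w\rangle\,\mathrm{vol}=F_u^*\big(\psi(\dot F,\cdot,\cdot,\cdot)\big),\qquad \dot F=\partial_\tau F_{u+\tau w}|_{\tau=0}.$$
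Then $\mathfrak F(u)=0$ exactly when $F_u$ is associative. For an associative $P$ in a torsion-free structure, the linearisation of this map is $D_P$ [M], up to a constant factor that we absorb.

Pointwise, $\mathfrak F(u)$ is a smooth function of $(u,\nabla u)$ with uniformly bounded derivatives up to order three. Put $\mathcal D=d\mathfrak F_0$. From (1) we obtain
$$\|\mathfrak F(0)\|_{C^{0,\alpha}}\le Ce^{-\delta T},\qquad \|d\mathfrak F_u-d\mathfrak F_{u'}\|\le C\|u-u'\|_{C^{1,\alpha}},\tag{2}$$
$$\|(\mathcal D-D_{P_v})u\|_{C^{0,\alpha}(U_v)}\le Ce^{-\delta T}\|u\|_{C^{1,\alpha}}.\tag{3}$$

**The linear estimate.** Given $u$, put
$$\mathcal E=e^{sT}\|\mathcal Du\|_{C^{0,\alpha}}+e^{-sT/2}\|u\|_{C^{1,\alpha}}.$$
By (3) and Lemma 2, there are $k_v\in K_{P_v}$ with $\|u-k_v\|_{C^{1,\alpha}(P_v^{T+2})}\le C\mathcal E$. Write $\|k\|=\max_v\|k_v\|_\infty$.

Compare the two approximations to $u$ at $t=T$ on each neck. Lemma 1(b) gives
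$$\max_e\|(\partial k)_e\|_\infty\le C(\mathcal E+e^{-sT}\|k\|).$$
Since $\kappa(G)\le e^{sT/4}$, we get $\|k\|\le Ce^{sT/4}\mathcal E$ for large $T$. The sets $P_v^{T+2}$ cover $P_G$, so $\|u\|_{C^{1,\alpha}}\le Ce^{sT/4}\mathcal E$. Absorbing the second term of $\mathcal E$ gives
$$\|u\|_{C^{1,\alpha}}\le e^{2sT}\|\mathcal Du\|_{C^{0,\alpha}}.\tag{4}$$
By (3), $\mathcal D$ is an elliptic differential operator on a closed 3-manifold, so it has index zero. By (4) it is invertible.

**The solution.** Put $\rho=e^{-\delta T/2}$. Consider $u\mapsto u-\mathcal D^{-1}\mathfrak F(u)$ on the closed ball of radius $\rho$ in $C^{1,\alpha}$. By (2) and (4), its Lipschitz constant is at most $Ce^{2sT}\rho\le\frac12$. It moves $0$ by at most $Ce^{(2s-\delta)T}\le\rho/2$.

It therefore has a unique fixed point $u$, which is smooth by elliptic regularity. Finally, $\|\mathcal D^{-1}d\mathfrak F_u-1\|\le\frac12$, so $d\mathfrak F_u$ is invertible and $F_u$ is rigid. ∎

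For a disjoint union of configurations, $\kappa$ is the maximum of the values on the components, and the construction acts on each component separately.

## 4. Embeddedness

Let $Z_\pm$ be framed building blocks whose K3 divisors are identified with one surface $X$ by a hyperkähler rotation. By [HHN], the manifolds $Y_\pm=S^1\times(Z_\pm\setminus X)$ form a matching pair with $M=\mathbb T^2\times X$; see [B, §2].

Let $\Gamma\subset Z_\pm$ be a smooth rational curve transverse to $X$. Call it

- a **cap** if it meets $X$ once and $N_\Gamma\cong\mathcal O\oplus\mathcal O(-1)$;
- a **tube** if it meets $X$ twice and $N_\Gamma\cong\mathcal O\oplus\mathcal O$.

In both cases, *nonzero holomorphic sections of $N_\Gamma$ have no zeros*.

The product $P_\Gamma=S^1\times(\Gamma\setminus X)$ is an ACyl associative with cross-section $\mathbb T^2\times(\Gamma\cap X)$. By [B, Lemmas 6.2 and 6.3],
$$K_{P_\Gamma}=H^0(N_\Gamma),\qquad \ker D_\Sigma=\bigoplus_{x\in\Gamma\cap X}T_xX,$$
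and $\iota$ is evaluation.

In this section $\mathcal T$ is a set of **pairwise disjoint** caps and tubes that is compact in the Hilbert schemes of $Z_\pm$. Let $d(\Gamma,\Gamma')$ be the Hausdorff distance for a fixed smooth metric on $Z_\pm$.

**Lemma 3.** *The $P_\Gamma$ form a compact family of tiles, and the following hold.*

*(a) $\inf|k|\ge c\sup|k|$ for all $k\in K_{P_\Gamma}$.*

*(b) For $\Gamma,\Gamma'$ in the same block, both $\operatorname{dist}(P_\Gamma,P_{\Gamma'})$ and $\operatorname{dist}(\Gamma\cap X,\Gamma'\cap X)$ are at least $c\,d(\Gamma,\Gamma')$.*

*(c) If $d(\Gamma,\Gamma')$ is small, then $P_{\Gamma'}$ is the graph over $P_\Gamma$ of a normal field with $C^2$-norm at most $C\,d(\Gamma,\Gamma')$.*

*Proof.* Since $H^1(N_\Gamma)=0$, the curves near $\Gamma$ form a smooth family $\Gamma_b$, with $b$ in a ball of $H^0(N_\Gamma)$.

The ACyl coordinates come from a smooth identification of a neighbourhood of $X$ with $\Delta\times X$, where the disc coordinate is $e^{-t-i\theta}$. Near each point of $\Gamma\cap X$, the curve $\Gamma_b$ is the graph of a map $\Delta\to X$ depending smoothly on $b$. This gives the parametrisations required in §2, with $\mu=1$. They are Lipschitz in $b$ for the cylindrical $C^r$-norms.

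Nonzero sections of $N_\Gamma$ have no zeros. Hence $\iota$ is injective, and (a) follows by compactness.

For the same reason, the map from the total space of the family to $Z_\pm$ is an immersion along $\Gamma$, and so an embedding near $\Gamma$. Thus $\operatorname{dist}_{Z_\pm}(\Gamma_b,\Gamma_{b'})$, $d(\Gamma_b,\Gamma_{b'})$ and $|b-b'|$ are comparable. This gives (c).

Curves of $\mathcal T$ that are not near each other in the Hilbert scheme are a definite distance apart, by compactness and disjointness. The ACyl metric dominates a multiple of the metric of $Z_\pm$, so (b) follows. ∎

Fix any sufficiently small $d_0>0$. A **pair** in a configuration is an ordered pair $\pi=(v,v')$ of distinct vertices of the same sign. Put $d(\pi)=d(\Gamma_v,\Gamma_{v'})$.

If $d(\pi)\le d_0$, each end $e$ of $P_v$ is near exactly one end $e'$ of $P_{v'}$. Crossing the edges $e,e'$ leads to vertices $v_1,v_1'$. These are distinct, because $e\ne e'$ and the two ends of a tube are a definite distance apart. Call $\pi_1=(v_1,v_1')$ a **neighbour** of $\pi$. Lemma 3(b) and (c) give
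$$d(\pi_1)\le C\,d(\pi).\tag{5}$$

Call $G$ **expansive** if from every pair one can reach a pair with $d>d_0$ by passing to neighbours finitely many times.

**Proposition 4.** *After increasing $T_0$, depending only on $\mathcal T$ and $d_0$, the immersion $\widetilde F=\widetilde F_G$ of Theorem A is an embedding whenever $G$ is expansive.*

*Proof.* On $U_v$, the map $\widetilde F$ is $C\rho$-close in $C^{1,\alpha}$ to the inclusion, so it is injective there. For a pair $\pi=(v,v')$ define
$$h_\pi(y)=\operatorname{dist}\big(\widetilde F(y),\widetilde F(U_{v'})\big)\quad(y\in P_v^{3T/2+2}),\qquad m(\pi)=\sup_{P_v^T}h_\pi.$$
By Lemma 3,
$$h_\pi\ge c\,d(\pi)-C\rho,\qquad\text{and}\qquad h_\pi\le C(d(\pi)+\rho)\ \text{ if }d(\pi)\le d_0.\tag{6}$$
Call $\pi$ **close** if $d(\pi)\le\rho^{1/2}$.

Suppose $\widetilde F(y)=\widetilde F(y')$ with $y\ne y'$. This point lies in $\{t_+\le T\}$ or in $\{t_-\le T\}$. Hence $y\in P_v^{T+1}$ and $y'\in P_{v'}^{T+1}$ for some pair $\pi=(v,v')$, which is close by (6). So it suffices to prove that $h_\pi>0$ on $P_v^{T+1}$ for every close pair.

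*Step 1: a Harnack inequality.* Let $\pi$ be close, and let $m^*(\pi)$ be the maximum of $m$ over $\pi$ and its neighbours. On the neck leading to a neighbour $\pi_1$, the functions $h_\pi$ and $h_{\pi_1}$ agree wherever both are defined. Consequently
$$h_\pi\le m^*(\pi)\ \text{ on }P_v^{3T/2+2},\qquad m(\pi_1)\ge\inf_{P_v^{T+1}}h_\pi.\tag{7}$$

Over $P_v^{3T/2+3}$, the sheets $\widetilde F(U_v)$ and $\widetilde F(U_{v'})$ are graphs of normal fields $\zeta,\zeta'$ of $C^{1,\alpha}$-norm $O(\rho^{1/2})$. Put $w=\zeta'-\zeta$. Then $|w|$ is comparable to $h_\pi$ at corresponding points.

Both graphs are associative. Subtracting their equations gives $(D_{P_v}+Q)w=0$, where $Q$ is a first-order linear operator whose coefficients are $O(\rho^{1/2})$ in $C^{0,\alpha}$. The interior Schauder estimate and (7) give, on $P_v^{3T/2}$,
$$\|w\|_{C^{1,\alpha}}\le Cm^*(\pi),\qquad\|D_{P_v}w\|_{C^{0,\alpha}}\le C\rho^{1/2}m^*(\pi).$$
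Since $e^{sT}\rho^{1/2}\le e^{-sT/2}$, Lemma 2 provides $k\in K_{P_v}$ with $|w-k|\le Ce^{-sT/2}m^*(\pi)$ on $P_v^{T+2}$. Lemma 3(a) now yields
$$\inf_{P_v^{T+1}}h_\pi\ge c_1m(\pi)-C_1e^{-sT/2}m^*(\pi).\tag{8}$$

*Step 2: comparison with neighbours.* Suppose $\pi$ is close and a neighbour $\pi_1$ is not. By (5), $d(\pi)\ge d(\pi_1)/C\ge\rho^{1/2}/C$, which is much larger than $\rho$. Then (6) gives $m(\pi_1)\le C_2m(\pi)$.

Put $A=\max\{2,C_2,2/c_1\}$. We claim that
$$m(\pi_1)\le A\,m(\pi)\quad\text{for every close }\pi\text{ and every neighbour }\pi_1.\tag{9}$$
If not, choose a counterexample with $m(\pi_1)$ maximal, which is possible because $G$ is finite. By the choice of $A$, the pair $\pi_1$ is close, and $\pi$ is one of its neighbours. Applying (7) and (8) to $\pi_1$ gives
$$\tfrac12c_1m(\pi_1)>m(\pi)\ge c_1m(\pi_1)-C_1e^{-sT/2}m^*(\pi_1).$$
For large $T$ this forces $m^*(\pi_1)>A\,m(\pi_1)$. So $\pi_1$ and one of its neighbours form a counterexample with a larger value of $m$. This contradiction proves (9).

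*Step 3: conclusion.* For close $\pi$ and large $T$, (8) and (9) give $h_\pi\ge\frac12c_1m(\pi)$ on $P_v^{T+1}$.

If $m(\pi)=0$, then all neighbours of $\pi$ have $m=0$ by (9), and they are close by (6). Iterating, every pair reachable from $\pi$ is close. This contradicts expansivity, so $m(\pi)>0$. ∎

## 5. A horseshoe of lines

### 5.1 The building blocks

In the K3 lattice $U^3\oplus E_8(-1)^2$, take primitive vectors $h_1,h_2$ of square 4 in the first and second copies of $U$. Choose a real vector $h_3\perp h_1,h_2$ of square 4, so general that the lattice vectors orthogonal to it are exactly $\mathbb Zh_1+\mathbb Zh_2$.

By surjectivity of the period map [H], there is a K3 surface $X$ with a hyperkähler triple satisfying $[\omega_i]=h_i$. Let $I_+,I_-$ be the anticommuting complex structures with Kähler forms $\omega_1,\omega_2$. Their Picard groups are generated by the ample classes $h_1$ and $h_2$ respectively. By Saint-Donat's theorem [SD], both $(X,I_\pm)$ are smooth quartic surfaces.

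We thus have two embeddings of the same 4-manifold $X$ in $\mathbb P^3$. For the framings $(\omega_1,\omega_2,\omega_3)$ and $(\omega_2,\omega_1,-\omega_3)$, the identity of $X$ is a hyperkähler rotation. We omit the sign $\pm$ when a statement applies to each embedding separately.

Let $g$ be a quartic cutting out a smooth curve $B\subset X$, and let $Z$ be the blow-up of $\mathbb P^3$ along $B$. Then $(Z,X)$ is a building block [B, Theorem 2.7]. It is framed as above, because $\mathcal O(1,1)$ on $Z\subset\mathbb P^3\times\mathbb P^1$ is ample and restricts to the hyperplane class of $X$. The resulting twisted connected sums are simply connected and have holonomy $G_2$ [K, CHNP].

The curves $B_+$ and $B_-$ can be chosen freely, without affecting the matching.

### 5.2 Secant lines

Let $L\subset\mathbb P^3$ be a line transverse to $X$. Its proper transform $\hat L\subset Z$ meets $X$ transversely in $(L\cap X)\setminus B$. For $z\in L\cap B$, let $\Pi_z$ be the plane spanned by $L$ and the tangent line of $B$ at $z$. Then
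$$N_{\hat L}=\{\text{local sections of }N_L=\mathcal O(1)\otimes\mathbb C^2\text{ tangent to }\Pi_z\text{ at each }z\in L\cap B\}.\tag{10}$$
To see this, take local coordinates in which $L$ is the $u_1$-axis and $B$ is the $u_3$-axis. In the chart $(u_1,u_2/u_1,u_3)$ of the blow-up, $N_{\hat L}$ is spanned by $u_1\partial_{u_2}$ and $\partial_{u_3}$.

**Lemma 5.** *(a) Suppose $L$ meets $B$ in exactly two or exactly three points, and the tangent lines of $B$ at two of them are skew. Then $\hat L$ is a tube or a cap, respectively.*

*(b) Let $L=\overline{ab}$ and $L'=\overline{a'b'}$ be distinct lines transverse to $X$, with $a,b,a',b'\in B$. Suppose $\overline{aa'}$ and $\overline{bb'}$ are skew, where $\overline{zz}$ means the tangent line of $B$ at $z$. Then $\hat L\cap\hat L'=\varnothing$.*

*Proof.* (a) By (10), $N_{\hat L}$ has degree $0$ or $-1$. A nonzero map $\mathcal O(1)\to N_L$ is a constant vector in $\mathbb C^2$. It cannot land in $N_{\hat L}$, because two of the planes $\Pi_z$ differ. So $N_{\hat L}$ has no summand of positive degree.

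(b) If $a\ne a'$ and $b\ne b'$, the four points are not coplanar, so $L\cap L'=\varnothing$. If, say, $a=a'$, then the proper transforms meet only if the plane spanned by $L$ and $L'$ contains the tangent line at $a$. This is impossible, since that plane contains $\overline{bb'}$. ∎

### 5.3 Three concurrent lines on each side

Choose $p,q_1,q_2\in X$ so that, in both embeddings, $L_1=\overline{pq_1}$ and $L_2=\overline{pq_2}$ are distinct lines transverse to $X$. For each embedding this is an open dense condition on $X^3$. In each embedding choose a third line $L_0$ through $p$, transverse to $X$ and not in the plane of $L_1,L_2$. Write
$$L_i\cap X=\{p,q_i,a_i,b_i\},\qquad i=0,1,2.$$
The points $p,q_1,q_2$ are common to both signs. The other points depend on the sign.

Choose planes $\Pi_i\supset L_i$, and put $l_i(z)=T_zX\cap T_z\Pi_i$ for $z\in L_i\cap X$. We require
$$l_i^+(p)\cap l_j^-(p)=0\quad(0\le i,j\le2),\qquad l_i^+(q_i)\cap l_i^-(q_i)=0\quad(i=1,2).\tag{11}$$
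To achieve this, fix the negative planes. The $I_+$-complex lines that meet a given real 2-plane nontrivially form the image of a circle. So each $\Pi_i^+$ only has to avoid finitely many such images in its pencil.

Take an affine chart containing the ten points of $X\cap(L_0\cup L_1\cup L_2)$, with coordinates $y_0,y_1,y_2$ in which $L_i$ is the $y_i$-axis. Regard quartics as polynomials of degree at most 4. Let $S$ consist of $q_0$ and the six points $a_i,b_i$.

**Lemma 6.** *There is a quartic with any prescribed values at the ten points and any prescribed differentials along $X$ at the points of $S$.*

*Proof.* At a point of $L_i\cap X$, the two coordinates other than $y_i$ are local coordinates on $X$. Polynomials
$$A(y_0)+y_1A'(y_0)+y_2A''(y_0),$$
with $A,A',A''$ of degrees at most $4,3,3$, therefore realise any data on $L_0$. Polynomials
$$y_1^2\big(A(y_1)+y_0A'(y_1)+y_2A''(y_1)\big),$$
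with degrees at most $2,1,1$, realise any values at $q_1,a_1,b_1$ and any differentials at $a_1,b_1$. They vanish to second order along $L_0$ and $L_2$, so they do not disturb the data there. Treat $L_2$ in the same way. ∎

Use Lemma 6 to choose quartics $g,g'$ vanishing on $S$, with the following properties.

- The quartic $g$ is nonzero at $p,q_1,q_2$. The kernel of $d(g|_X)$ is $l_i(z)$ at $z=a_i,b_i$. At $q_0$ it is a complex line different from $l_0(q_0)$.
- The differential $d(g'|_X)$ vanishes at each $a_i$ and is nonzero on each $l_i(b_i)$.

The quartics $y_0^2y_1^2,\ y_1^2y_2^2,\ y_2^2y_0^2$ vanish to second order on the three lines and have no other common zeros in $\mathbb P^3$. After adding a general combination of them to $g$, Bertini's theorem shows that $g$ cuts out a smooth curve on $X$.

Our curve $B$ will be cut out by
$$g_{\eta,\varepsilon}=g+\eta g'+\varepsilon g'',\qquad0<\varepsilon\le\eta\ll1,$$
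with $g''$ chosen below. It is smooth for small parameters.

### 5.4 Solving the matching equations for all words at once

Use exponential charts to identify neighbourhoods of $p,q_1,q_2,q_0^\pm$ in $X$ with balls in their tangent spaces. For $x$ near $p$ and $y$ near $q_i$, the line $\overline{xy}$ meets $X$ in two further points $a(x,y)$ and $b(x,y)$, near $a_i$ and $b_i$. We impose
$$g_{\eta,\varepsilon}(a(x,y))=g_{\eta,\varepsilon}(b(x,y))=0.\tag{12}$$

Let $\lambda_i$ be a linear equation of $\Pi_i$. To first order, $g(a)$ and $g(b)$ are nonzero multiples of $\lambda_i(a)$ and $\lambda_i(b)$. Since $\lambda_i$ is affine along $\overline{xy}$, these two values are related to $\lambda_i(x),\lambda_i(y)$ by an invertible matrix. After multiplication by a constant invertible matrix, (12) therefore becomes
$$d\lambda_i(x)=\varepsilon\gamma_i+R,\qquad d\lambda_i(y)=\varepsilon\gamma_i'+R'.\tag{13}$$

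Here $(\gamma_i,\gamma_i')$ is an invertible linear function of $(g''(a_i),g''(b_i))$, so by Lemma 6 it can be chosen freely. The terms $R,R'$ are *remainders*. By this we mean smooth functions of the point variables and of $\varepsilon,\eta$ that vanish when the point variables and $\varepsilon$ are zero, and that have zero differential at the origin.

Given a word $W=i_1\dots i_n$ in the letters $1,2$, consider the chain
$$q_0^+\overset{+}{\longrightarrow}p\overset{-}{\longrightarrow}q_{i_1}\overset{+}{\longrightarrow}p\overset{-}{\longrightarrow}q_{i_2}\overset{+}{\longrightarrow}\cdots\overset{-}{\longrightarrow}q_{i_n}\overset{+}{\longrightarrow}p\overset{-}{\longrightarrow}q_0^-.$$
We also allow cyclic words, taken up to rotation and *primitive*, meaning not a proper power. For these, delete the first and last arrows and identify the first and last $p$. An arrow between $p$ and $q_i$ has **type** $i$.

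We seek a point $x_\nu\in X$ near each entry of the chain. For each arrow we impose (12), in the embedding given by its sign. At the two extremities we also impose $x_\nu\in B_\pm$. This equation has the form $dg(x_\nu)=\varepsilon\cdot\text{const}+\text{remainder}$.

By (13), exactly two complex equations have a linear part involving $x_\nu$, and those linear parts involve no other point. By (11) and the choice of $dg$ at $q_0$, they form a real isomorphism from the tangent space of $X$ to $\mathbb C^2$. So the whole system is
$$x_\nu=\varepsilon\xi_\nu+R_\nu(x_{\nu-1},x_\nu,x_{\nu+1},\varepsilon,\eta),$$
where the vectors $\xi_\nu$ and the remainders $R_\nu$ come from a finite list independent of $W$.

On the ball $\max_\nu|x_\nu|\le(1+\max|\xi_\nu|)\varepsilon$, the remainders are $O(\varepsilon\eta)$ and have Lipschitz constant $O(\eta)$. For small $\eta$, the contraction principle gives a solution for **every** $W$, with
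$$|x_\nu-\varepsilon\xi_\nu|\le C\varepsilon\eta.\tag{14}$$
The constant $C$ is independent of $W$, $\varepsilon$ and $\eta$.

It remains to choose $g''$. Suppose $x_\nu$ is near $p$, between a positive arrow of type $i$ and a negative arrow of type $j$. Then $\xi_\nu$ is the vector $\xi_{ij}\in T_pX$ defined by
$$d\lambda_i^+(\xi_{ij})=\gamma_i^+,\qquad d\lambda_j^-(\xi_{ij})=\gamma_j^-.$$
For $i\ne i'$, let $\Lambda^\pm_{ii'}=T_pX\cap(T_pL_i^\pm+T_pL_{i'}^\pm)$. This is an $I_\pm$-complex line. We choose the six numbers $\gamma_i^\pm$ so that
$$\xi_{ij}-\xi_{i'j'}\notin\Lambda^+_{ii'}\ \text{ if }i\ne i',\qquad\xi_{ij}-\xi_{i'j'}\notin\Lambda^-_{jj'}\ \text{ if }j\ne j'.\tag{15}$$

Such a choice exists. If $i\ne i'$, changing $\gamma_i^+$ alone fixes $\xi_{i'j'}$ and moves $\xi_{ij}$ by an arbitrary vector of $l_j^-(p)$. Also $l_j^-(p)\ne\Lambda_{ii'}^+$, because no real 2-plane is invariant under both $I_+$ and $I_-$. The same argument applies with the signs exchanged. So each of the finitely many conditions in (15) excludes a proper real subspace of $\mathbb C^6$.

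### 5.5 The resulting configurations

Take the closure of the set of all lines that occur, for all words. Let $\mathcal T$ be the set of their proper transforms. Each word gives a graph $G_W$ whose vertices are the arrows, labelled by the corresponding curves. Its edges are the points $x_\nu$ other than the two extremities.

**Proposition 7.** *Choose $\eta$ small, and then $\varepsilon$ small compared with $\eta$. Then:*

*(a) $\mathcal T$ is a compact set of pairwise disjoint caps and tubes. The curves of type 0 are caps and the others are tubes.*

*(b) $\sup_W\kappa(G_W)<\infty$.*

*(c) For small $d_0$, every finite disjoint union of the $G_W$, for distinct $W$, is expansive.*

*Proof.* (a) A line of type $i$ is within $C\varepsilon$ of $L_i$. It meets $B$ in exactly one point near each of $a_i$ and $b_i$, in one more point near $q_0$ if $i=0$, and nowhere else.

Write $X=\{f=0\}$. The proper transform of the line is the graph of $[f:g_{\eta,\varepsilon}]$ on it, after cancelling these common zeros. It therefore varies continuously with the line, and $\mathcal T$ is compact.

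For small $\eta\ne0$ and $\varepsilon=0$, the tangent lines of $B$ at $a_i$ and $b_i$ are skew, by the choice of $g'$. So for $\varepsilon$ small compared with $\eta$, every secant of $B$ through two points within $C\varepsilon$ of $a_i$ is skew to every secant through two points within $C\varepsilon$ of $b_i$. Lemma 5 shows that the curves are caps and tubes, and that distinct curves of the same sign and type are disjoint.

Now take positive lines of types $i\ne i'$. They have direction vectors $e_i+O(\varepsilon)$ and $e_{i'}+O(\varepsilon)$, where $e_0,e_1,e_2$ is the coordinate basis. By (14), they pass through points $x=\varepsilon\xi_{ij}+O(\varepsilon\eta)$ and $x'=\varepsilon\xi_{i'j'}+O(\varepsilon\eta)$, for some $j,j'$. The determinant of $x-x'$ and the two direction vectors is
$$\varepsilon\det(\xi_{ij}-\xi_{i'j'},e_i,e_{i'})+O(\varepsilon\eta).$$
By (15) this is nonzero for small $\eta$, so the lines are skew. Negative lines are treated in the same way.

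(b) First consider $\varepsilon=\eta=0$ and $L=L_i$. The conditions in (10) at $a_i$ and $b_i$ force a global section of $N_L$ to be tangent to $\Pi_i$ everywhere. If $i=0$, the third condition forces it to vanish at $q_0$. Thus the conditions are linearly independent, and evaluation maps $H^0(N_{\hat L_i})$ isomorphically onto
$$l_i(p)\oplus l_i(q_i)\quad(i=1,2),\qquad l_0(p)\quad(i=0).$$
By continuity, the evaluation images of all curves in $\mathcal T$ converge uniformly to these subspaces as $\eta\to0$.

Given $k=(k_v)$ on $G_W$, let $N$ be the largest norm of a boundary value $k_v(x_\nu)$. At each edge $e$, the two boundary values lie within $o(1)N$ of two planes that are transverse by (11). Hence each of them has norm at most
$$C\big(|(\partial k)_e|+o(1)N\big).$$
Here $C$ is independent of $W,\varepsilon,\eta$, and $o(1)\to0$ uniformly as $\eta\to0$. For small $\eta$ we get $N\le2C\max_e|(\partial k)_e|$.

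Now fix $\eta$ and $\varepsilon$. Lemma 3(a) gives $\max_v\|k_v\|_\infty\le C'N$, with $C'$ independent of $W$. This proves (b).

(c) Take $d_0$ smaller than the Hausdorff distance between any two curves of the same sign and different types. Positive arrows always point towards $p$, and negative arrows always point away from it. So the neighbours of a pair with $d\le d_0$ are the pair of predecessors and the pair of successors, where these exist.

Suppose no pair with $d>d_0$ can be reached from $(v,v')$. Then the sequences of types read forwards and backwards from $v$ agree with those read from $v'$. These sequences determine the word and the position in it; for cyclic words this uses primitivity. Hence $v=v'$, a contradiction. ∎

## 6. Proof of Theorem B

Fix $\eta$ and $\varepsilon$ as in Proposition 7. This fixes the building blocks and the compact family $\mathcal T$. By Proposition 7(b), we can choose a single $T\ge T_0$ with $\kappa(G_W)\le e^{\delta T/40}$ for all $W$. Put $(Y,\phi_0)=(Y_T,\phi_T)$, and let $\phi$ be torsion-free with $\|\phi-\phi_0\|_{C^4}\le e^{-\delta T}$.

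Theorem A gives a rigid associative $A_W$ for every word $W$. Apply Proposition 4 to $G_W\sqcup G_{W'}$ for $W\ne W'$. It shows that the $A_W$ are embedded and pairwise disjoint.

**Topology.** Let $\theta_\pm$ be the coordinate on the circle factor of $Y_\pm$. In the neck, $\theta_\mp$ is the angular coordinate around $X$ in $Z_\pm$.

A cap in $Z_\pm$ gives a solid torus whose meridian is the $\theta_\mp$-circle. A tube in $Z_\pm$ gives $\mathbb T^2\times[0,1]$. Passing from one end of it to the other preserves the $\theta_\pm$-circle and reverses the $\theta_\mp$-circle.

For an ordinary word, $A_W$ is therefore a union of two solid tori whose meridians meet once, so $A_W\cong S^3$. For a cyclic word of length $n$, it is the torus bundle over the circle with monodromy $(-1)^n$.

**Counting.** There are $c,C>0$ such that a word of length $n$ gives
$$c(n+1)\le\operatorname{vol}(A_W)\le C(n+1).$$
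There are $2^n$ ordinary words of length $n$, and at least $2^n/(2n)$ primitive cyclic words of length $n$ when $n$ is large. This gives exponential growth for each of the three diffeomorphism types.

The volume of an associative equals $\langle[\phi],[A_W]\rangle$. Since the volumes are unbounded, infinitely many homology classes occur for each type.

Finally, pairing with a fixed basis of closed 3-forms shows that only $O(V^{b_3(Y)})$ classes in $H_3(Y;\mathbb Z)$ contain a cycle of volume at most $V$. By the pigeonhole principle, the number of the $A_W$ of each type in a single class is unbounded. ∎
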